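\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem*{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem*{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\theoremstyle{definition}
\newtheorem*{Definition}{Definition}

\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newtheorem*{Example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hf}{\hat f}
\newcommand{\hx}{\hat x}
\newcommand{\hy}{\hat y}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Area-preserving toral coverings]{Ergodicity and virtual expansion of area-preserving toral coverings}
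\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every area-preserving $C^2$ self-covering of the two-torus of degree at least two is ergodic, and in fact Kolmogorov, provided that its linear part has no eigenvalue $\pm1$. No hyperbolicity or genericity is assumed. For real-analytic maps in these homotopy classes we determine exactly which ones are virtually expanding. In particular, every real-analytic area-preserving covering homotopic to an expanding map is exponentially mixing.
\end{abstract}

\maketitle

\section{Introduction}
A smooth expanding map that preserves volume is exponentially mixing, because its Perron-Frobenius operator has a spectral gap. Tsujii \cite{T} showed that this operator is still quasi-compact when covectors are expanded only on average over preimages. He called such maps \emph{virtually expanding} and suggested that they are generic among volume-expanding maps. A non-invertible covering that preserves volume is always volume-expanding, and one may ask how much of this picture holds for \emph{every} such map. On the two-torus, Andersson \cite{A16}, taking up a suggestion of Pujals, proved that all area-preserving coverings homotopic to a non-invertible hyperbolic or expanding linear map are topologically transitive. He left their ergodicity open. To our knowledge, ergodicity has since been obtained only under further hypotheses on the derivative, such as partial hyperbolicity with accessibility \cite{HT}, non-uniform hyperbolicity with large stable manifolds or with an averaged growth condition \cite{ACS, LOP}, or averaged expansion of the conorm \cite{A26}.

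We show that no such hypothesis is needed: the homotopy class alone forces ergodicity and mixing. For real-analytic maps it also forces virtual expansion, with one explicit exception. The proof studies a backward orbit chosen at random. As for random diffeomorphisms \cite{BRH}, the unstable direction may or may not depend on this choice. If it does, unstable curves cross each other, and we combine the Hopf argument with plane topology in the spirit of \cite{RHTU}. (The use of such crossings was proposed in \cite{ACS}.) The main point is the other case. There an entropy argument shows that unstable curves are straight when viewed in the linear model, and this turns out to be very restrictive. The last section mentions the questions that remain.

\section{Main result}
Let $m$ be the Lebesgue measure on $\T^2=\R^2/\Z^2$. Throughout, $f:\T^2\to\T^2$ is a $C^2$ local diffeomorphism with $d\ge2$ sheets that preserves $m$. With $J=|\det Df|$, this means that the Perron-Frobenius operator
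\[
Pu(x)=\sum_{y\in f^{-1}(x)}\frac{u(y)}{J(y)}
\]
satisfies $P1=1$. In particular $J_-:=\min J>1$. We fix a lift $F$ of $f$. It is a diffeomorphism of $\R^2$ with $F(z+k)=F(z)+Ak$ for $k\in\Z^2$, where $A$ is an integer matrix with $|\det A|=d$, the \emph{linear part} of $f$.

If $\pm1$ are not eigenvalues of $A$, there are two possibilities. Either both eigenvalues have modulus greater than $1$ (the \emph{expanding case}), or they are real quadratic irrationals and exactly one has modulus less than $1$ (the \emph{saddle case}).

For $\mu>0$ we put, following \cite{T},
\[
B^\mu(f)=\sup_{x\in \T^2,\ |\xi|=1}\ \sum_{y\in f^{-1}(x)}\frac{|(D_yf)^*\xi|^{-\mu}}{J(y)},
\]
where $\xi$ runs over the unit covectors at $x$.

\begin{Definition}
The map $f$ is \emph{virtually expanding} if $B^\mu(f^n)<1$ for some $\mu>0$ and $n\ge1$. It is \emph{exceptional} if we are in the saddle case and $\Theta\circ f=A\circ\Theta$ for a continuous map $\Theta:\T^2\to\T^2$ homotopic to the identity.
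\end{Definition}

\begin{Remark}
In the saddle case a semi-conjugacy to $A$ always exists on $\R^2$, but for non-invertible maps it need not descend to the torus. See \cite{GX} for the rigidity that follows when it does and $f$ is partially hyperbolic.
\end{Remark}

\begin{Theorem}
Let $f$ be an area-preserving $C^2$ local diffeomorphism of $\T^2$ with at least two sheets, whose linear part has no eigenvalue $\pm1$.
\begin{enumerate}
\item The natural extension of $(f,m)$ is a Kolmogorov automorphism. In particular $f$ is ergodic and mixing of all orders.
\item If $f$ is real-analytic, it is virtually expanding if and only if it is not exceptional.
\end{enumerate}
\end{Theorem}

\begin{Remark}
The condition on $A$ is sharp, since a linear map with an eigenvalue $\pm1$ is not ergodic. Part (1) is false for $C^1$ maps: take the product of the doubling map with a non-ergodic $C^1$ expanding circle map that preserves length \cite{Q}.
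\end{Remark}

\begin{Example}
Every homotopy class with $d\ge 2$ contains an area-preserving $C^\infty$ map that is not virtually expanding; see the appendix. So analyticity is needed in (2), and (1) cannot be deduced from virtual expansion.
\end{Example}

Together with Tsujii's theorem, the two parts give a rate of mixing.

\begin{Corollary}
Let $f$ be as in Theorem, real-analytic and not exceptional. (The last condition is automatic if $f$ is homotopic to an expanding map.) For every small $\mu>0$ there are $C>0$ and $\rho<1$ such that
\[
\left|\int u\cdot v\circ f^n\,dm-\int u\,dm\int v\,dm\right|\le C\rho^n\|u\|_{H^\mu}\|v\|_{L^2}\qquad(n\ge0).
\]
The same conclusion holds for every area-preserving $C^\infty$ map that is sufficiently $C^1$ close to $f$.
\end{Corollary}

\begin{proof}
By part (2) and Jensen's inequality there is $n$ such that $B^{2\mu}(f^n)<1$ for all small $\mu>0$, and this persists under $C^1$ small area-preserving perturbations. The theorem of \cite{T} says that, for a $C^\infty$ map satisfying this inequality, $P$ has essential spectral radius less than $1$ on the Sobolev space $H^\mu$. By part (1), $P^nu\to0$ weakly in $L^2$ whenever $\int u\,dm=0$. Hence $P$ has no eigenvalue of modulus at least $1$ on the functions of mean zero in $H^\mu$, and its spectral radius there is less than $1$.
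\end{proof}

\section{Proof of Theorem}
We identify measures and subsets of $\T^2$ with their periodic lifts to $\R^2$. Let $\Gamma$ be the countable group of diffeomorphisms of $\R^2$ generated by $F$ and the integer translations. The letter $C$ denotes constants that may change from line to line.

\subsection{Random backward orbits}
Let $\hat M$ be the space of full orbits $\hx=(x_n)_{n\in\Z}$ of $f$, with shift $\hf$ and projection $\pi(\hx)=x_0$. On $\pi^{-1}(x)$ let $\PP_x$ be the law of the Markov chain $x=x_0,x_{-1},x_{-2},\dots$ that moves from a point to its preimage $y$ with probability $1/J(y)$. We write $\EE_x$ for the expectation.

A probability measure $\nu$ on $\T^2$ is \emph{stationary} if $\int Pu\,d\nu=\int u\,d\nu$ for all continuous $u$. Such a measure is $f$-invariant, its invariant lift to $\hat M$ is $\hat\nu=\int\PP_x\,d\nu(x)$, and
\begin{equation}\label{eq:jac}
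\nu(F(S))=\int_SJ\,d\nu\qquad\text{for Borel sets }S\subset\R^2.
\end{equation}
Thus $\Gamma$ preserves the $\nu$-null sets. The measure $m$ is stationary. So are almost all of its ergodic components. Indeed, if $\cB$ is the Borel $\sigma$-algebra, invariant sets belong to $f^{-1}\cB$, and $(Pu)\circ f$ is the conditional expectation of $u$ given $f^{-1}\cB$.

Let $\lambda_1\ge\lambda_2$ be the Lyapunov exponents. Since $\lambda_1+\lambda_2\ge\log J_-$, we always have $\lambda_1>0$. Let $E^u(\hx)$ be the sum of the Oseledets spaces with positive exponent, and let
\[
W(\hx)=\Big\{\hy\in\hat M:\ \limsup_{n\to\infty}\tfrac1n\log \dist(x_{-n},y_{-n})<0\Big\}.
\]
We use the following standard facts of Pesin theory. They go back to \cite{Pe, LS, LY}; see \cite{QXZ} and \cite[\S5]{ACS} for endomorphisms. In (P1), $\nu$ is any invariant measure. In (P2) and (P3) it is ergodic with $\lambda_2\le0$.

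\begin{itemize}
\item[(P1)] For $\hat\nu$-a.e.\ $\hx$, the set $W(\hx)$ is a line if $\lambda_2\le0$ and a plane if $\lambda_2>0$. It depends measurably on $\hx$, and $\pi$ restricts to a $C^1$ immersion of it, tangent to $E^u(\hx)$ at $\hx$. Its compact subsets shrink exponentially under $\hf^{-n}$ in the induced metric. The lifts of this immersion to $\R^2$ are injective; we call them \emph{leaves}.

\item[(P2)] For each small $\varepsilon>0$ there are a measurable function $K\ge1$ with $e^{-\varepsilon}\le K\circ\hf/K\le e^\varepsilon$ and affine charts $\Psi_{\hx}$ centred at $x_0$, with first axis $E^u(\hx)$, $\|D\Psi_{\hx}\|\le C$ and $\|D\Psi_{\hx}^{-1}\|\le K(\hx)$, with the following properties. In the charts at $\hx$ and $\hf\hx$, the derivative of $f$ at the origin is diagonal, and its $i$-th entry has modulus between $e^{\lambda_i-\varepsilon}$ and $e^{\lambda_i+\varepsilon}$. Within distance $1/K(\hx)$ of the origin, the second derivatives of $f$ and of its local inverse are bounded by $K(\hx)$.

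\item[(P3)] There is a measurable partition $\eta$ of $\hat M$ with $\eta(\hx)\subset W(\hx)$ a.e., such that $\hf^{-1}\eta$ refines $\eta$ and $H(\hf^{-1}\eta\mid\eta)$ equals the entropy $\Ent(\nu)<\infty$.

\item[(P4)] Up to an $\hat m$-null set, $\{\lambda_2\le0\}\subset\hat M$ is a countable union of sets, each measurably partitioned into open arcs of the lines $W(\hx)$, on which the conditional measures of $\hat m$ have densities bounded away from $0$ and $\infty$. The same holds for $\{\lambda_2>0\}$ with open discs in place of arcs. It also holds for $m$ on $\{\lambda_2<0\}\subset\T^2$ with arcs of stable manifolds.
\end{itemize}
By (P4), backward contraction and Poincar\'e recurrence,
\begin{equation}\label{eq:null}
\text{an $\hat m$-null set meets $\hat m$-a.e.\ $W(\hx)$ in a set of zero leaf volume.}
\end{equation}

\subsection{Leaves viewed in the linear model}
Let $V=\R^2$ in the expanding case. In the saddle case let $V$ be the quotient of $\R^2$ by the contracting eigenline. Write $\varpi:\R^2\to V$ for the projection. The matrix $A$ acts on $V$ with $\|A^{-n}\|\le C\theta^n$ for some $\theta<1$. As in \cite{Fr}, the limit $h=\lim A^{-n}\circ\varpi\circ F^n$ exists, $h-\varpi$ is continuous and periodic, and
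\[
h\circ F=A\circ h.
\]
In the saddle case we shall also consider functions $\tau:\R^2\to\R$ such that
\begin{equation}\label{eq:tau}
\tau\circ F=\Lambda\tau,\qquad \tau(z+k)=\tau(z)+\ell(k)\quad(k\in\Z^2),
\end{equation}
where $\ell$ is a linear form of norm one with $\ell\circ A=\Lambda\ell$.

\begin{Lemma}\label{lem:conc}
There are $C,\kappa>0$ such that $\nu(S)\le C\delta^\kappa$ for every stationary $\nu$, every $\delta>0$ and every Borel set $S\subset\R^2$ of diameter less than $1$ that satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] $h(S)$ lies within distance $\delta$ of a proper affine subspace of $V$.
\item[(b)] We are in the saddle case, and a function $\tau$ satisfying \eqref{eq:tau} oscillates by at most $\delta$ on $S$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Assume (b) and $\nu(S)>0$. Let $n$ be the least integer with $J_-^n\nu(S)>1$. By \eqref{eq:jac} we have $\nu(F^nS)>1$, so two points of $F^nS$ differ by some $k\in\Z^2\setminus\{0\}$. Here $|k|\le\|Df\|_\infty^n$. The kernel of $\ell$ has quadratic irrational slope, so
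\[
|\Lambda|^n\delta\ge|\ell(k)|\ge C^{-1}|k|^{-1}\ge C^{-1}\|Df\|_\infty^{-n}.
\]
Since $\nu(S)\le J_-^{1-n}$, the claim follows. Taking $\tau=h$ gives (a) in the saddle case.

Assume (a) in the expanding case, with $\delta$ small. Then $h(S)$ lies in a rectangle $R$ of bounded diameter and area at most $C_0\delta$. Let $n$ be the largest integer with $C_0\delta d^n<1/2$. Fix $x\in\T^2$ with lift $z$. The points of $f^{-i}(x)$ are the projections of $F^{-i}(z+k)$ for $k\in\Z^2/A^i\Z^2$. So a backward orbit of $x$ is a nested sequence of cosets of the groups $A^i\Z^2$.

If $x_{-n}$ lies in the projection of $S$, the $n$-th coset meets $A^nR-h(z)$. This convex set has area less than $1/2$, so its lattice points are collinear. They lie in a progression
\[
\{k_0+jw:0\le j<N\},\qquad N\le C\|A^n\|.
\]
Call $i\in\{0,\dots,n-1\}$ \emph{full} if the progression meets all the $d$ cosets of $A^{i+1}\Z^2$ inside some coset of $A^i\Z^2$. Let $o_i$ be the order of $w$ in $\Z^2/A^i\Z^2$, which is non-decreasing in $i$. If $i$ is full, then $o_i<N$ and $o_{i+1}=d\,o_i$. Hence at most $1+\log_dN$ indices are full.

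The spectral radius of $A$ is less than $d$, so at least $cn-C$ indices are not full, where $c>0$ depends only on $A$. At each of them, whatever happened before, the next coset misses the progression with probability at least $1/\max J$. Therefore
\[
\nu(S)=\int\PP_x\{x_{-n}\in S+\Z^2\}\,d\nu(x)\le(1-1/\max J)^{cn-C}\le C\delta^\kappa.\qedhere
\]
\end{proof}

In the next two lemmas $\nu$ is ergodic and stationary, with $\lambda_2\le0$.

\begin{Lemma}\label{lem:flat}
For $\hat\nu$-a.e.\ $\hx$, no neighbourhood of $x_0$ in its leaf is mapped by $h$ into a proper affine subspace of $V$.
\end{Lemma}

\begin{proof}
Suppose that this fails on a set $Y$ of positive measure. Apply (P2) with $12\varepsilon<\min\{\lambda_1,\kappa|\log\theta|\}$. Shrinking $Y$, we find $K_0,r>0$ such that, for all $\hx,\hy\in Y$, we have $K(\hx)\le K_0$, the leaf arc $W_r(\hx)$ of radius $r$ about $x_0$ is mapped by $h$ into a proper affine subspace, and this arc has slope at most $1/3$ in the coordinates $\Psi_{\hy}$.

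Let $n$ be large, and let $\hx,\hy\in Y$ satisfy $|x_0-y_0|\le e^{-6\varepsilon n}$, where we use nearby lifts to the plane. For $0\le j\le n$ let $Q_j=[-r_j,r_j]^2$ in the chart at $\hf^j\hy$, with $r_j=2K_0e^{-6\varepsilon n+3\varepsilon j}$. On $Q_j$ the derivative of $f$ differs from its value at the origin by $O(e^{-2\varepsilon n})$. Since $\lambda_2\le0$, the image of a graph of slope at most $1/3$ that crosses $Q_j$ from left to right contains such a graph crossing $Q_{j+1}$. The arc $W_r(\hx)$ crosses $Q_0$. So it contains a point $z$ with $|F^nz-F^ny_0|\le1$, and then $|h(z)-h(y_0)|\le C\theta^n$.

Divide $\T^2$ into $O(e^{12\varepsilon n})$ squares of diameter at most $e^{-6\varepsilon n}$. The part of $Y$ over one of them has measure at least $C^{-1}e^{-12\varepsilon n}$. Fix $\hx$ in this part and let $\hy$ vary in it. Lemma~\ref{lem:conc}(a) gives $e^{-12\varepsilon n}\le C\theta^{\kappa n}$, which is false for large $n$.
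\end{proof}

Let $\cT=\bigcap_{n\ge0}f^{-n}\cB$ modulo $\nu$-null sets. We regard it as an $\hf$-invariant $\sigma$-algebra on $\hat M$.

\begin{Lemma}\label{lem:tail}
The conditional measures of $\hat\nu$ given $\eta\vee\cT$ have no atoms, and hence neither do those given $\eta$. For $\hat\nu$-a.e.\ $\hx$, the map $h$ is unbounded on both halves into which $x_0$ divides its leaf.
\end{Lemma}

\begin{proof}
Let $\cR$ be a finite $\cT$-measurable partition, and let $\cP$ be a finite partition of $\T^2$ into sets on which $f$ is injective. Write $\cR_n=\bigvee_{j=0}^{n-1}f^{-j}\cR$, and similarly $\cP_n$. Since $\cR_n$ is $f^{-n}\cB$-measurable and $\cP_n$ separates the points of each fibre of $f^n$,
\[
H(\cP_n\vee\cR_n)\ge H(\cR_n)+H(\cP_n\mid f^{-n}\cB)\ge H(\cR_n)+n\log J_-.
\]
Thus $\Ent(\nu)\ge\lim n^{-1}H(\cR_n)+\log J_-$. On the other hand, (P3) and the chain rule give
\[
n\Ent(\nu)=H(\hf^{-n}\eta\mid\eta)\le H(\cR_n)+nH(\hf^{-1}\eta\mid\eta\vee\cR).
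\]
Hence $H(\hf^{-1}\eta\mid\eta\vee\cR)\ge\log J_-$. As $H(\hf^{-1}\eta\mid\eta)$ is finite, we may let $\cR$ increase to $\cT$. We find that the conditional information $I$ of $\hf^{-1}\eta$ given $\eta\vee\cT$ has positive integral. Since $\cT$ is invariant, the conditional measure of $(\hf^{-n}\eta)(\hx)$ given $\eta\vee\cT$ is $\exp(-\sum_{j=0}^{n-1}I(\hf^j\hx))$. This tends to $0$ a.e., which proves the first claim.

A leaf has only countably many endpoints of maximal arcs on which $h$ is constant. So, by the first claim and Lemma~\ref{lem:flat}, $h$ is almost surely non-constant on each half of the leaf. Let $\Delta(\hx)\in(0,\infty]$ be the smaller of the diameters of the images of the two halves. Then $\Delta\circ\hf^n\ge C^{-1}\theta^{-n}\Delta$, and recurrence gives $\Delta=\infty$ a.e.
\end{proof}

In particular almost every leaf has a unit speed parametrization $\gamma_{\hx}:\R\to\R^2$ with $\gamma_{\hx}(0)$ over $x_0$. It is unique up to reversal and integer translation.

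\subsection{Leaves that do not depend on the past}
Let $\nu$ be stationary with $\lambda_2\le0$. We say that $\nu$ has \emph{deterministic directions} if $E^u(\hx)$ agrees $\hat\nu$-a.e.\ with a function of $x_0$. We say that it has \emph{deterministic leaves} if the same holds for the whole curve $\gamma_{\hx}$, up to reversal and integer translation. Both parts of Theorem rest on the following statement.

\begin{Proposition}
Suppose that an ergodic stationary measure $\nu$ with $\lambda_2\le0$ has deterministic leaves. Then $f$ is exceptional and $\lambda_2<0$.
\end{Proposition}

\begin{proof}
\emph{Step 1: $h$ straightens the leaves.}
Put $c=h\circ\gamma_{\hx}$. For $s\in\R$ let $\cS^\pm(s)$ be the closure in $C([0,1],V)$ of the set of paths
\[
r\mapsto c(s\pm\vartheta(r))-c(s),\qquad\vartheta\text{ continuous and non-decreasing},\quad\vartheta(0)=0.
\]
Let $\Phi(\hx)$ be the unordered pair $\{\cS^+(0),\cS^-(0)\}$. The closed subsets of a Polish space form a standard Borel space under the Effros structure, and $\Phi$ is measurable for this structure. By hypothesis $\Phi$ is a function of $x_0$. It does not depend on the parametrization of the leaf, so $\Phi\circ f=A\Phi$. Hence $\Phi=A^{-n}\Phi\circ f^n$ for all $n$, and $\Phi$ is $\cT$-measurable.

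By Lemma~\ref{lem:tail}, almost every leaf has an uncountable set of parameters at which the ordered pair $(\cS^+,\cS^-)$ takes one and the same value and the conclusion of Lemma~\ref{lem:flat} holds. This set contains arbitrarily close triples $s<s'<t$ in a fixed bounded interval. For such a triple, let $\alpha$ be the path $c|_{[s,t]}-c(s)$, let $v=c(t)-c(s)$, and let $\delta$ be the diameter of $\alpha$. We have $\delta>0$ by Lemma~\ref{lem:flat} at $s'$.

The concatenation of $\alpha$ with a path in $\cS^+(t)=\cS^+(s)$ belongs to $\cS^+(s)$. By induction, the concatenation $\alpha^j$ of $j$ translated copies of $\alpha$ is a uniform limit of monotone reparametrizations of paths $c|_{[s,T]}-c(s)$. By uniform continuity, a compact interval contains only boundedly many non-overlapping subintervals whose images under $c$ have diameter at least $\delta/2$. So the intervals $[s,T]$ used to approximate $\alpha^j$ exhaust $[s,\infty)$ as $j\to\infty$. It follows that, for $s\le r\le r'$, the vector $c(r')-c(r)$ is within $\delta$ of $\{0,v,2v,\dots\}$, because the increments of $\alpha^j$ have this property. Using $\cS^-$ we get the same for $r\le r'\le t$. Therefore
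\[
\dist\big(c(r')-c(r),\,[0,\infty)\,v\big)\le2\delta\qquad\text{for all }r\le r'.
\]
We have $v\neq0$ since $c$ is unbounded. Let $t-s\to0$ along a sequence for which $v/|v|$ converges. Then $\delta\to0$, and we conclude that $c$ moves monotonically along a straight line. By Lemma~\ref{lem:flat} this forces $\dim V=1$. So we are in the saddle case, and $c:\R\to V$ is monotone and, by Lemma~\ref{lem:tail}, onto.

\emph{Step 2: the semi-conjugacy.}
Let $\Lambda$ be the eigenvalue of $A$ with $|\Lambda|<1$, and let $\ell$ be a linear form of norm one with $\ell\circ A=\Lambda\ell$. The function $\omega=\ell\circ F-\Lambda\ell$ is periodic. Define
\[
\tau(z)=\lim_{n\to\infty}\Lambda^n\ell(F^{-n}z)=\ell(z)-\sum_{j\ge1}\Lambda^{j-1}\omega(F^{-j}z).
\]
Then $\tau$ is continuous, $\tau-\ell$ is bounded, $\tau\circ F=\Lambda\tau$, and
\begin{equation}\label{eq:almost}
|\tau(z+k)-\tau(z)-\ell(k)|\le C|\Lambda|^n\qquad\text{for }k\in A^n\Z^2.
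\end{equation}
We show that $\tau-\ell$ is periodic.

For two points $z,z'$ of a leaf, their backward orbits have lifts $z_{-j},z'_{-j}$ with $Fz_{-j-1}-Fz'_{-j-1}=z_{-j}-z'_{-j}\to0$. Hence $|\ell(z-z')|\le2\|\omega\|_\infty/(1-|\Lambda|)$. So $\ell$ and $\tau$ have uniformly bounded oscillation on leaves.

By hypothesis there is a well-defined leaf $L_z$ through $\nu$-a.e.\ $z\in\R^2$, and $TL_z=L_{Tz}$ for all $T\in\Gamma$. Let $\cL$ be the $\Gamma$-orbit of one typical leaf. For $L\in\cL$ the oscillation of $\tau$ on $F^{-n}L$ is bounded independently of $n$. So $\tau$ has a constant value $\tau(L)$ on $L$.

By Step 1, $L$ is a properly embedded line that runs from one end to the other of a strip $\{|\ell-\tau(L)|\le C\}$. Its complement has two components. We say that the one containing $\{\ell\gg0\}$ is \emph{above} $L$ and the other is \emph{below}. This notion is preserved by translations and by $F^{\pm2}$. Applying $F^{-2n}$ with $n$ large, we see that
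\begin{equation}\label{eq:order}
\text{$z$ is above $L$ if $\tau(z)>\tau(L)$, and below $L$ if $\tau(z)<\tau(L)$.}
\end{equation}

If $k\in\Z^2$ and $\ell(k)>0$, then $\tau(L+k)\ge\tau(L)$. Otherwise $L+k$ is below $L$, so $L+(j+1)k$ is below $L+jk$ for all $j$. By \eqref{eq:order} the sequence $\tau(L+jk)$ is then non-increasing, although it equals $j\ell(k)+O(1)$.

Now let $k\in\Z^2$ be arbitrary. Since $\ell(A^n\Z^2)$ is dense in $\R$, there is $k'\in A^n\Z^2$ with $0<\ell(k-k')<1/n$. By the last paragraph and \eqref{eq:almost},
\[
\tau(L+k)\ge\tau(L+k')\ge\tau(L)+\ell(k)-1/n-C|\Lambda|^n.
\]
So $\tau(L+k)\ge\tau(L)+\ell(k)$, and replacing $(L,k)$ by $(L+k,-k)$ gives equality. In particular the values $\tau(L)$, $L\in\cL$, are dense in $\R$.

Finally take any $z\in\R^2$. If $\tau(L)<\tau(z)$, then $z+k$ is above $L+k$, and so $\tau(z+k)\ge\tau(L)+\ell(k)$. Hence $\tau(z+k)\ge\tau(z)+\ell(k)$, and equality follows as before. Thus \eqref{eq:tau} holds. The map $(\varpi,\ell)^{-1}\circ(h,\tau)$ descends to a semi-conjugacy on $\T^2$ homotopic to the identity, so $f$ is exceptional.

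\emph{Step 3: the exponent.}
Suppose that $\lambda_2=0$. Take a typical $\hx$ and let $S$ be the disc of radius $e^{-6\varepsilon n}$ about $x_0$, with $n$ large. By (P2), the inverse branch of $f^n$ along $\hx$ maps $S$ to a set of diameter at most $1$. By \eqref{eq:tau}, $\tau$ oscillates by at most $C|\Lambda|^n$ on $S$. Lemma~\ref{lem:conc}(b), applied to $m$, gives $e^{-12\varepsilon n}\le C|\Lambda|^{\kappa n}$. This is false for small $\varepsilon$ and large $n$.
\end{proof}

To use the proposition we must pass from deterministic directions to deterministic leaves. We do this in Lemma~\ref{lem:leb} for the Lebesgue measure, and in Lemma~\ref{lem:analytic} for all ergodic stationary measures of an analytic map.

\subsection{Families of curves}
A \emph{box} is a small parallelogram with rational vertices and affine coordinates $(s,t)\in[-1,1]^2$. A \emph{horizontal graph} in it is the graph of a $C^1$ function $g:[-1,1]\to(-1/2,1/2)$ with $|g'|\le1$. We write $ds_g$ for the measure $ds$ on this graph. A \emph{horizontal family} is a probability measure $\sigma$ on horizontal graphs such that
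\[
\bar\sigma:=\int ds_g\,d\sigma(g)\le Cm.
\]
Vertical graphs and families are defined by exchanging $s$ and $t$.

To a horizontal family we attach the function
\[
a(s,t)=\sigma\{g:g(s)\le t\}.
\]
It equals $0$ for $t\le-1/2$ and $1$ for $t\ge1/2$. The law of $g(s)$ has density at most $C$ for almost every $s$, and hence for every $s$ by continuity. So $a$ is Lipschitz in $t$. Since $a(s',t)\le a(s,t+|s-s'|)$, it is Lipschitz on the box. In the sense of distributions,
\begin{equation}\label{eq:da}
\partial_ta=\bar\sigma,\qquad\partial_sa=-\int g'\,ds_g\,d\sigma(g).
\end{equation}
In particular $da=0$ a.e.\ outside any set that carries $\bar\sigma$.

Such families come from (P4). Take one of the sets partitioned into arcs there, and let $Y$ be the union of the subarcs that project to horizontal graphs in a given box. If $Y$ has positive measure, the law of the graph through a random point of $Y$ is a horizontal family. Indeed $\bar\sigma$ is comparable to $\pi_*(\hat m|_Y)\le m$, or to $m|_Y$ for stable arcs. The same is true for any subcollection of these subarcs of positive measure.

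Let $Z\subset\T^2$ be the set of points $x$ at which $\lambda_2\le0$ and $E^u(\hx)$ equals a fixed line $E(x)$ for $\PP_x$-a.e.\ $\hx$. All transition probabilities are positive, so $f^{-1}Z\subset Z$ modulo null sets. Since $m$ is invariant, $Z$ and the line field $E$ are $\Gamma$-invariant modulo null sets.

We shall use the Hopf argument in the following form. Let $\Pi$ be the Pinsker $\sigma$-algebra of $(\hf,\hat m)$; it contains the invariant sets.

\begin{Lemma}\label{lem:hopf}
The $\sigma$-algebra $\Pi$ is generated by $\phi\circ\pi$ for a Borel function $\phi:\T^2\to[0,1]$. This function is a.e.\ constant, with respect to leaf volume, on almost every leaf and on almost every stable arc of \textup{(P4)}.
\end{Lemma}

\begin{proof}
Let $\cP^{(i)}$ be the partition into dyadic squares of side $2^{-i}$. By the Rokhlin--Sinai theory \cite{Ro}, $\Pi$ is generated by the Pinsker algebras of the processes $(\hf,\cP^{(i)})$, and each of these coincides with both the future tail and the past tail of the process. Using the future tails we get $\Pi\subset\pi^{-1}\cB$, and so $\phi$ exists.

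By the Borel--Cantelli lemma, almost every orbit satisfies $\dist(x_n,\partial\cP^{(i)})>n^{-2}$ for all large $|n|$. Any orbit exponentially asymptotic to it, forwards or backwards, therefore has eventually the same itinerary in that direction. So, off a null set, $\phi$ is constant on stable manifolds and $\phi\circ\pi$ is constant on the sets $W(\hx)$. Now apply (P4) and \eqref{eq:null}.
\end{proof}

\begin{Lemma}\label{lem:leb}
Almost every ergodic component of $m|_Z$ has deterministic leaves. Consequently $\lambda_2<0$ a.e.\ on $Z$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:hopf} and \eqref{eq:null}, almost every leaf over $Z$ lies in $Z$, and is tangent to $E$, at almost all of its points. Consider the countably many horizontal families given by the unstable arcs of (P4) over $Z$, together with their functions $a$, defined on boxes in the plane. By \eqref{eq:da}, $da$ vanishes on $E$ at almost every point of $Z$ in the box. By invariance the same holds for $a\circ T$ with $T\in\Gamma$. These functions are Lipschitz and countable in number. So \eqref{eq:null} shows that almost every leaf $\gamma$ over $Z$ has the following property.
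\begin{itemize}
\item[(i)] For all $a$ and all $T\in\Gamma$, the function $a$ is constant on every subarc of $T\gamma$ in the interior of its box.
\end{itemize}

Call a graph $g$ \emph{regular} for a family if, for each rational $s$, the equation $a(s,t)=a(s,g(s))$ has the unique solution $t=g(s)$. Almost every graph is regular, because $a(s,\cdot)$ is the continuous distribution function of $g(s)$. Thus, for almost every $\hx$ over $Z$, a neighbourhood of $x_0$ in its leaf is part of a regular graph. By backward contraction and recurrence, almost every leaf $\gamma$ over $Z$ has a second property.
\begin{itemize}
\item[(ii)] Every compact subarc of $\gamma$ is mapped by some $T\in\Gamma$ into the interior of a regular graph of one of the families.
\end{itemize}

Let $\gamma_1,\gamma_2:\R\to\R^2$ be unit speed leaves satisfying (i) and (ii). The set of $r$ at which they have the same position and velocity is closed. We show that it is open. Given such an $r$, choose $T$ so that $T\gamma_1$ is part of a regular graph $g_1$ near the parameter $r$. Near this parameter $T\gamma_2$ is also the graph of a function $g_2$. By (i) we have $a(s,g_2(s))=a(s,g_1(s))$ locally. So $g_1=g_2$ at nearby rational $s$, and hence at all nearby $s$.

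For a.e.\ $x\in Z$, the leaves of $\PP_x$-almost all $\hx$ are tangent to $E(x)$ at $x$, so they coincide. The last assertion now follows from the proposition.
\end{proof}

Say that a set $X$ \emph{supports a bump} if there is a compactly supported Lipschitz function $\psi\ge0$ on $\R^2$, not identically zero, with $d\psi=0$ a.e.\ outside $X$. Such a set has positive measure.

\begin{Lemma}\label{lem:cross}
Let $\sigma$ be a horizontal family and $\sigma'$ a vertical family in the same box. Suppose that a real Borel function $u$ is a.e.\ constant on almost every curve of both. Then one level set of $u$ carries both $\bar\sigma$ and $\bar\sigma'$, and this level set supports a bump.
\end{Lemma}

\begin{proof}
Let $a,a'$ be the functions attached to $\sigma,\sigma'$. In view of its boundary values, the map $(a,a')$ sends the box onto $[0,1]^2$. By the area formula $da\wedge da'\ne0$ on a set of positive measure. So $\bar\sigma$ and $\bar\sigma'$ are not mutually singular.

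The same applies to the normalized restrictions of $\sigma$ and $\sigma'$ to sets of positive measure. Hence, if the value of $u$ lies in a Borel set $I$ with positive $\sigma$-probability, it lies in $I$ with $\sigma'$-probability one, and vice versa. So this value is almost surely a single constant. The function $a(1-a)a'(1-a')$, extended by zero, is the required bump.
\end{proof}

Suppose that $X\subset\{\lambda_2\le0\}\setminus Z$ has positive measure. For a.e.\ $x\in X$, two independent backward orbits of $x$ give transversal unstable arcs with positive probability. Two such arcs contain a horizontal and a vertical graph in some box around $x$. There are only countably many boxes and sets in (P4). Therefore
\begin{equation}\label{eq:box}
\begin{gathered}
\text{some box has a horizontal family $\sigma$ and a vertical family $\sigma'$,}\\
\text{both coming from (P4), with $\bar\sigma(X)>0$.}
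\end{gathered}
\end{equation}
Here both families consist of unstable arcs. If instead $X\subset\{\lambda_2<0\}$ has positive measure, the same reasoning gives \eqref{eq:box} with $\sigma'$ consisting of stable arcs.

\subsection{Proof of part (1)}\label{ss:K}
We claim that every set $X_0=\phi^{-1}(I)$ of positive measure contains a level set of $\phi$ that supports a bump. If $\lambda_2>0$ on a part of $X_0$ of positive measure, then by Lemma~\ref{lem:hopf} there is an open disc on which $\phi$ is a.e.\ equal to a constant in $I$, and the claim is clear. Otherwise, by Lemma~\ref{lem:leb}, one of the sets $X_0\cap\{\lambda_2<0\}$ and $X_0\cap\{\lambda_2\le0\}\setminus Z$ has positive measure. The claim then follows from \eqref{eq:box} and Lemmas~\ref{lem:hopf} and~\ref{lem:cross}.

Suppose that $\Pi$ is not trivial. Then there are two distinct level sets $X,X'$ of $\phi$ that support bumps $\psi,\psi'$. They are atoms of $\Pi$ of positive measure, so they are invariant under an iterate of $f$. This iterate also satisfies the hypotheses of Theorem. Replacing $f$ by it, we may assume that $\Gamma$ preserves $X$ and $X'$ modulo null sets.

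For each $T\in\Gamma$, the Lipschitz map $(\psi,\psi'\circ T):\R^2\to\R^2$ has zero Jacobian a.e., so its image is a null set. Choose $(c,c')$ outside all these images, with $0<c<\max\psi$ and $0<c'<\max\psi'$. Filling in the holes of a component of $\{\psi>c\}$, we get a bounded simply connected domain $D$. Its boundary is connected and lies in $\{\psi=c\}$. Define $D'$ in the same way from $\psi'$ and $c'$. For all $T,T'\in\Gamma$, the bounded domains $TD$ and $T'D'$ have disjoint connected boundaries. So they are either disjoint or nested.

We show that they cannot be nested. Suppose for instance that $D_1=TD$ is contained in $D_1'=T'D'$. Applying a power of $F$, we may assume that $D_1$ has area greater than $1$. Then $D_1$ meets $D_1+k$ for some $k\in\Z^2\setminus\{0\}$. If $D_1+jk\subset D_1'$, then $D_1+(j+1)k$ meets $D_1'$. It cannot contain $D_1'$, because a bounded set contains no non-trivial translate of itself. So it is contained in $D_1'$. By induction $D_1'$ is unbounded, a contradiction.

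Thus $\bigcup_{T\in\Gamma}TD$ and $\bigcup_{T\in\Gamma}TD'$ project to disjoint, non-empty, $f$-invariant open subsets of $\T^2$. But the main theorem of \cite{A16} states that an area-preserving covering of $\T^2$ with at least two sheets, whose linear part has no eigenvalue $\pm1$, has a dense forward orbit. This contradiction shows that $\Pi$ is trivial, which is part (1). \qed

\subsection{Proof of part (2)}
The first lemma is the usual stationary measure argument for random matrix products \cite{FK}. See \cite{DD} for the analogue of virtual expansion for random diffeomorphisms.

\begin{Lemma}\label{lem:crit}
If $f$ is not virtually expanding, there is an ergodic stationary measure with $\lambda_2\le0$ and deterministic directions.
\end{Lemma}

\begin{proof}
For a unit covector $\xi$ at $x$ put $\xi_n=(D_{x_{-n}}f^n)^*\xi$. For fixed $n$ we have
\[
B^\mu(f^n)=\sup_{x,\xi}\EE_x|\xi_n|^{-\mu}=1-\mu\min_{x,\xi}\EE_x\log|\xi_n|+O(\mu^2).
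\]
So for every $n$ there is a starting point $(x,\xi)$ with $\EE_x\log|\xi_n|\le0$.

The sequence $(x_{-j},\xi_j/|\xi_j|)$ is a Markov chain on the unit cotangent bundle, with continuous transition probabilities. Average its first $n$ distributions, started from the point just chosen, and take a weak limit. We get a stationary law for which the mean of $\log|\xi_1|$ is non-positive. Some ergodic component has the same property. Its projection $\nu$ to $\T^2$ is ergodic and stationary.

By the ergodic theorem, for $\nu$-a.e.\ $x$ there is $\xi$ such that $\lim n^{-1}\log|\xi_n|\le0$ for $\PP_x$-a.e.\ $\hx$. For $v\in E^u(\hx)$ we get $\xi(v)=\xi_n((D_{x_{-n}}f^n)^{-1}v)\to0$. Hence $E^u(\hx)=\ker\xi$ for $\PP_x$-a.e.\ $\hx$.
\end{proof}

\begin{Lemma}\label{lem:analytic}
Let $f$ be real-analytic. If an ergodic stationary measure $\nu$ with $\lambda_2\le0$ has deterministic directions, then it has deterministic leaves.
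\end{Lemma}

\begin{proof}
Put $\chi=-\lambda_2\ge0$ and $E(x_0)=E^u(\hx)$, and apply (P2) with $\varepsilon<\lambda_1/100$. The graph transform that constructs local unstable curves can be carried out on holomorphic graphs over discs of radius comparable to $1/K$. So the leaves are real-analytic, and the local unstable curves have second derivatives $O(K)$ in the charts. Composing each chart with a shear and multiplying $K$ by a constant, we obtain analytic coordinates $(p,q)$ that satisfy the bounds of (P2) and in which the local unstable curve is $\{q=0\}$. The curves $\gamma_{\hx}$ are analytic on $\R$, so it suffices to show that their germs at $x_0$ do not depend on the past.

The probability
\[
\beta_n(y)=\PP_y\big\{\,\|(D_{y_{-n}}f^n)^{-1}|_{E(y)}\|\ge e^{-2\lambda_1n/3}\big\}
\]
tends to $0$ for $\nu$-a.e.\ $y$. By Egorov's theorem it does so uniformly on sets $G$ of measure arbitrarily close to $1$. By Lemma~\ref{lem:tail}, for almost every $\hx$ the point $x=x_0$ is accumulated along its leaf by other points $y$ of one such set $G$, at which the leaf is tangent to $E(y)$. Fix such a typical $\hx$.

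Suppose that, with positive $\PP_x$-probability, the leaf of $\hx'$ has a different germ from that of $\hx$. In the chart at $\hx'$, the leaf of $\hx$ is then a graph $q=bp^k+O(p^{k+1})$ with $b\ne0$ and $k\ge2$. Choose a set $Y$ of such $\hx'$ with $\PP_x(Y)>0$ on which $k$ is constant, $K\le K_0$, and this expansion holds uniformly with $|b|^{\pm1}$ bounded.

Let $y\in G$ be one of the points above, at a small distance $t$ from $x$ along the leaf of $\hx$. Let $n$ be the largest integer with
\[
t^ke^{(\chi+\lambda_1/2)n}\le1.
\]
For $\hx'\in Y$, pull back $y$ and a unit vector of $E(y)$ by the inverse branches along $\hx'$. Denote the results, in the chart at $\hf^{-j}\hx'$, by $(p_j,q_j)$ and $(v_j,w_j)$. Initially
\[
|p_0|\le Ct,\qquad|q_0|\le Ct^k,\qquad|v_0|\le C,\qquad|w_0|\ge C^{-1}t^{k-1}.
\]
Put $K_j=K_0e^{\varepsilon j}$. The inverse branches preserve the axis $\{q=0\}$. So, as long as $K_j(|p_j|+|q_j|)$ is small,
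\begin{align*}
|p_{j+1}|&\le e^{-\lambda_1+2\varepsilon}|p_j|+|q_j|,& |q_{j+1}|&\le e^{\chi+2\varepsilon}|q_j|,\\
|v_{j+1}|&\le e^{-\lambda_1+2\varepsilon}|v_j|+|w_j|,& |w_{j+1}|&\ge e^{\chi-2\varepsilon}|w_j|-K_j|q_j||v_j|.
\end{align*}
The first line gives, by induction for $0\le j\le n$,
\begin{equation}\label{eq:shadow}
|q_j|\le Ce^{-\lambda_1n/3},\qquad|p_j|\le C\big(te^{-\lambda_1j/2}+e^{-\lambda_1n/3}\big).
\end{equation}
In particular $K_j(|p_j|+|q_j|)$ does stay uniformly small when $t$ is small.

Next let $R_j=K_j|q_j||v_j|/|w_j|$, so that $R_0\le Ct$. While $R_j$ is small we have $|w_{j+1}|\ge e^{\chi-3\varepsilon}|w_j|$, and therefore
\[
R_{j+1}\le e^{-\lambda_1+8\varepsilon}R_j+e^{6\varepsilon}K_j|q_j|.
\]
So $R_j$ stays small for all $j\le n$. After $n$ steps the pulled back vector has length at least
\[
|w_n|/K_n\ge C^{-1}t^{k-1}e^{(\chi-4\varepsilon)n}\ge C^{-1}t^{-1}e^{-(\lambda_1/2+4\varepsilon)n}\ge e^{-2\lambda_1n/3}.
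\]

Thus each word $(x'_{-1},\dots,x'_{-n})$ with $\hx'\in Y$ is shadowed by a backward word $(y_{-1},\dots,y_{-n})$ of $y$ that is counted in $\beta_n(y)$. By \eqref{eq:shadow}, $\sum_{j\le n}\dist(x'_{-j},y_{-j})$ tends to $0$ with $t$, uniformly on $Y$. So the probabilities of the two words differ by a factor of at most $2$. Moreover distinct words have distinct shadows, since the preimages of a point are uniformly separated. We conclude that $\beta_n(y)\ge\PP_x(Y)/2$. But $n\to\infty$ as $t\to0$, and this contradicts the choice of $G$.
\end{proof}

If $f$ is real-analytic and not virtually expanding, then Lemmas~\ref{lem:crit} and~\ref{lem:analytic} and the proposition show that $f$ is exceptional.

Conversely, let $f$ be exceptional. Composing a lift of $\Theta$ with $\ell$ and adding a constant, we get a continuous $\tau$ that satisfies \eqref{eq:tau} with $|\Lambda|<1$. It is constant on every leaf, by backward contraction. Its level sets are $m$-null by Lemma~\ref{lem:conc}(b). Hence $\lambda_2\le0$ a.e., and \eqref{eq:box} and Lemma~\ref{lem:cross}, with $u=\tau$, show that $m(Z)=1$. Let $\xi$ be a unit covector annihilating $E(x)$. Then
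\[
\int\EE_x\log|\xi_n|\,dm(x)=n\int\lambda_2\,dm\le0.
\]
By Jensen's inequality $B^\mu(f^n)\ge1$ for all $\mu>0$ and $n\ge1$. This completes the proof of Theorem. \qed

\section{A concluding remark}
When $\lambda_2\ne0$ almost everywhere, the argument of \S\ref{ss:K} does not need Lemma~\ref{lem:leb}, and it uses the linear part only through transitivity. Applying it to an invariant set and its complement, we see that in every non-invertible homotopy class on $\T^2$ a transitive area-preserving $C^2$ covering with non-zero exponents is ergodic. This gives the ergodicity, though not its stability, asked for in \cite[Question 3]{ACS}.

Several questions remain. We obtain no rate of mixing for exceptional maps, nor for smooth maps like those in the appendix. Sobolev spaces of variable order, as proposed at the end of \cite{T}, may be suitable there. We have not proved the Bernoulli property. Finally, our arguments use the topology of the plane in an essential way, and we do not know whether part (1) of Theorem holds on tori of higher dimension.

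\appendix
\section{Smooth maps that are not virtually expanding}
Let $A$ be an integer matrix with $d=|\det A|\ge2$, and let $I\subset\T^2$ be a short segment. Then $A^{-1}(I)$ consists of disjoint segments $I_1',\dots,I_d'$. Fix $L>d$ and choose disjoint subsegments $I_1,\dots,I_d$ of $I$, each of length $|I|/L$.

There is an area-preserving $C^\infty$ diffeomorphism $\varphi$, isotopic to the identity, that maps each $I_j$ affinely onto $I_j'$. To see this, join the two systems of parametrized arcs by an isotopy of disjoint embedded arcs. Since arcs are simply connected, the velocity field of this isotopy extends to a time-dependent Hamiltonian vector field on $\T^2$. Let $\varphi$ be its time-one map.

The map $f=A\circ\varphi$ has $J\equiv d$ and is homotopic to $A$. Moreover
\[
f^{-1}(I)=I_1\cup\dots\cup I_d\subset I,
\]
and $f$ stretches each $I_j$ by the factor $L$. Let $\xi$ be a unit covector at a point of $I$ that annihilates the direction of $I$. Then $|\xi_n|=(d/L)^n$ along every backward orbit. Hence $B^\mu(f^n)\ge(L/d)^{\mu n}>1$ for all $\mu>0$ and $n\ge1$.

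\begin{thebibliography}{99}

\bibitem{A16} M.~Andersson, \emph{Transitivity of conservative toral endomorphisms}, Nonlinearity \textbf{29} (2016), 1047--1055.

\bibitem{A26} M.~Andersson, \emph{Stably ergodic endomorphisms with positive Lyapunov exponents}, arXiv:2610.17000.

\bibitem{ACS} M.~Andersson, P.~D. Carrasco and R.~Saghin, \emph{Non-uniformly hyperbolic endomorphisms}, arXiv:2206.08295.

\bibitem{BRH} A.~Brown and F.~Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. \textbf{30} (2017), 1055--1132.

\bibitem{DD} J.~DeWitt and D.~Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.

\bibitem{Fr} J.~Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. \textbf{14} (1970), 61--93.

\bibitem{FK} H.~Furstenberg and Y.~Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. \textbf{46} (1983), 12--32.

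\bibitem{GX} R.~Gu and M.~Xia, \emph{Semi-conjugacy rigidity for endomorphisms derived from Anosov on the 2-torus}, arXiv:2311.12669.

\bibitem{HT} A.~Hammerlindl and A.~Tyler, \emph{Ergodicity of partially hyperbolic endomorphisms}, arXiv:2505.05620.

\bibitem{LS} F.~Ledrappier and J.-M. Strelcyn, \emph{A proof of the estimation from below in Pesin's entropy formula}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 203--219.

\bibitem{LY} F.~Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms. I}, Ann. of Math. \textbf{122} (1985), 509--539.

\bibitem{LOP} Y.~Lima, D.~Obata and M.~Poletti, \emph{Measures of maximal entropy for non-uniformly hyperbolic maps}, preprint, 2024.

\bibitem{Pe} Ya.~B. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys \textbf{32} (1977), no.~4, 55--114.

\bibitem{QXZ} M.~Qian, J.-S. Xie and S.~Zhu, \emph{Smooth ergodic theory for endomorphisms}, Lecture Notes in Math., vol. 1978, Springer, 2009.

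\bibitem{Q} A.~Quas, \emph{Non-ergodicity for $C^1$ expanding maps and $g$-measures}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 531--543.

\bibitem{RHTU} F.~Rodriguez Hertz, M.~A. Rodriguez Hertz, A.~Tahzibi and R.~Ures, \emph{Uniqueness of SRB measures for transitive diffeomorphisms on surfaces}, Comm. Math. Phys. \textbf{306} (2011), 35--49.

\bibitem{Ro} V.~A. Rokhlin, \emph{Lectures on the entropy theory of measure-preserving transformations}, Russian Math. Surveys \textbf{22} (1967), no.~5, 1--52.

\bibitem{T} M.~Tsujii, \emph{Virtually expanding dynamics}, arXiv:2203.16103.

\end{thebibliography}

\end{document}
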